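# A reduction principle for the number of excursion components of random spherical harmonics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the number of connected components of level and excursion sets of random spherical harmonics of degree $\ell$. We prove that the centred count is a multiple of the centred squared $L^2$ norm of the harmonic, up to an error of size $\ell^{5/4}$. This gives exact variance asymptotics of order $\ell^3$ and a central limit theorem at every nonzero level where the mean density of components has nonzero derivative. For the number of nodal domains the main term vanishes, and the variance is $O(\ell^{5/2})$. At nonzero levels we also find the next term, with error $O(\ell)$. All results hold for the random plane wave as well.

## 1. Introduction

Marinucci and Wigman [1] showed that the fluctuations of the area of an excursion set of a random spherical harmonic come from a single Hermite term, which vanishes at level zero. Similar reduction principles are now known for other *local* functionals, such as the nodal length and the Euler characteristic [2, 3, 4]. We prove one for the number of connected components, which is not local.

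### Setting

We treat two models together. In both, $f$ is a centred Gaussian field of unit variance.

* **Sphere.** The space is the sphere of radius $\kappa=\ell+\frac12$, and $\mathbb E f(x)f(y)=P_\ell(\cos(d(x,y)/\kappa))$. This is the random spherical harmonic of degree $\ell$, rescaled to have wavelength of order one. We let $\Omega$ be the whole sphere and put $L=\kappa$.
* **Plane.** The space is $\mathbb R^2$, and $\mathbb E f(x)f(y)=J_0(|x-y|)$. We put $\kappa=\infty$ and $\Omega=LQ$, where $Q$ is a fixed compact convex set with nonempty interior.

Let $N_{LS}(u)$ and $N_{ES}(u)$ be the numbers of components of $\{f=u\}$ and of $\{f\ge u\}$ contained in $\Omega$. We write $N(u)$ for either count. On the sphere, the number of nodal domains is $N_{LS}(0)+1$. Let $\nu(u)=\lim_{L\to\infty}\mathbb EN(u)/|\Omega|$ be the Nazarov–Sodin density of the planar model [7, 10].

With $H_q$ the Hermite polynomials, put $h_q=\int_\Omega H_q(f(x))\,dx$. It is standard that $\operatorname{Var}h_4\asymp L^2\log L$ and $\operatorname{Var}h_2\sim\sigma^2L^3$, where
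$$\sigma^2=16\pi^2\quad\text{(sphere)},\qquad \sigma^2=\frac2\pi\int_Q\int_Q\frac{dx\,dy}{|x-y|}\quad\text{(plane)}.$$

### Previous results

Bogomolny and Schmit [5] predicted that the number of nodal domains has variance of order $L^2$. To our knowledge, the best rigorous results were as follows.

* On the sphere, Nazarov and Sodin [6, 8] proved $cL^{\eta}\le\operatorname{Var}N_{LS}(0)\le CL^{4-2/15}$ for some small $\eta>0$.
* In the plane, Priya [9] proved $\operatorname{Var}N_{LS}(0)\le CL^{4-1/8}$. Beliaev, McAuley and Muirhead [12] improved this to $\operatorname{Var}N(u)\le CL^{7/2}$ at every level.
* In the plane, the same authors [11] proved $\operatorname{Var}N(u)\ge cL^3$ when $u\ne0$ and $\nu$ has a nonzero derivative at $u$ in a Dini sense. They conjectured that $L^3$ is the true order at generic levels, with lower order at certain anomalous levels. The central limit theorem is left open in [12].

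For smooth fields, central limit theorems for component counts were known only for integrable covariances [13, 14]. Wiener chaos has been used to study cluster counts of the discrete Gaussian free field [15], and cancellations in low-order chaoses for non-local functionals of random waves [16].

### New results

Throughout, $L$ is large, $\|\cdot\|_p$ is the $L^p(\mathbb P)$ norm, and constants do not depend on $L$.

**Theorem 1.** For every $u\in\mathbb R$ there is a number $a_L(u)$ such that
$$\big\|N(u)-\mathbb EN(u)-a_L(u)h_2\big\|_2\le CL^{5/4},$$
with $C$ independent of $u$. Moreover $a_L(0)=0$, the function $\nu$ is $C^1$ on $\mathbb R\setminus\{0\}$, and $a_L(u)\to-\frac12u\nu'(u)$ for $u\neq0$. In the plane, $a_L(u)$ equals its limit.

**Corollary 2.**

1. $\operatorname{Var}N(0)\le CL^{5/2}$. In particular, the number of nodal domains of a random spherical harmonic has variance $O(\ell^{5/2})$.
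2. For $u\ne0$, $\ L^{-3}\operatorname{Var}N(u)\to\frac14\sigma^2u^2\nu'(u)^2$.
3. Jointly for any finite set of nonzero levels,
$$L^{-3/2}\big(N(u)-\mathbb EN(u)\big)\ \xrightarrow{\ d\ }\ -\tfrac12\sigma u\nu'(u)\,G,$$
where $G$ is a single standard Gaussian variable.

The limit is thus fully degenerate across levels, as it is for the area in [1].

The Dini derivative condition of [11] is verified in [10, Proposition 2.20]; see also [11, Corollary 2.17]. Since $\nu$ is $C^1$, it says that $\nu'(u)\neq0$. Hence the limiting variance is positive

* for $N_{ES}$, at every $u\notin\{0\}\cup[0.87,1)$;
* for $N_{LS}$, whenever $|u|\ge1$.

For the second-order result, fix a point $o$ and let $B(x,r)$ denote a closed ball. A *loop* is a compact component of $\{f=u\}$. For dyadic $R=1,2,4,\dots$ with $R\le\kappa/100$, let $Y_R$ be the number of loops in $B(o,4R)$ of diameter at least $R/2$. For $R=1$ we drop the condition on the diameter. Consider the estimate
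$$\|Y_R\|_2\le CR^\gamma\quad\text{for all such }R.\tag{H$_\gamma$}$$
We show that $(\mathrm H_1)$ always holds. At $u=0$, the analogy with critical percolation predicts $(\mathrm H_0)$.

**Theorem 3.** For every $u\ne0$ there are numbers $b_L(u)$, bounded in $L$, such that
$$\big\|N(u)-\mathbb EN(u)-a_L(u)h_2-b_L(u)h_4\big\|_2\le C_uL .$$
The same holds at $u=0$ if $(\mathrm H_\gamma)$ holds there for some $\gamma<\frac12$.

In the plane, the variance therefore drops to $O(L^2\log L)$ at every nonzero critical point of $\nu$.

We do not prove the Bogomolny–Schmit prediction. The last sentence of Theorem 3 is our only conditional result on component counts. It shows that a weak crossing estimate would give the predicted upper bound up to one logarithm. We do not determine whether $b_L(0)$ tends to zero.

Theorem 3 needs a new percolation estimate. Let $p(R,v)$ be the probability that $\{f\ge v\}$ contains a path from $B(o,R)$ to $\partial B(o,2R)$.

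**Theorem 4.** For all $v,t>0$ there is $C$ such that $p(R,v)\le CR^{-t}$ for $1\le R\le\kappa/4$, in both models.

The earlier off-critical estimates of this kind for spherical harmonics have exponent $\frac12$, up to logarithms [19].

### Method

We write $N$, up to a small error, as the spatial integral of one rotation-invariant functional $X$. The field in a ball of radius $R$ is essentially determined by $O(R)$ angular modes, a fact used for lower bounds in [11]. Using it, we approximate $X$ within $O(1/M)$ by a function of $O(M)$ modes.

The main new step is Proposition 6. It bounds the fluctuations of the integral of an *arbitrary* invariant function of $O(M)$ modes, in all chaoses at once. No chaos coefficient of the count needs to be computed, and Theorem 1 needs no percolation theory. The localisation and stability arguments follow ideas of Nazarov and Sodin [6, 7].

## 2. Angular modes

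Use polar coordinates $(r,\phi)$ about $o$. Put $\theta=r/\kappa$ and $D=D(r)=\kappa\sin\theta$. In the plane, put $D(r)=r$.

On the sphere, let $d_{mm'}(r)$, for $|m|,|m'|\le\ell$, be the Wigner function $d^\ell_{mm'}(\theta)$. In the plane, let $d_{mm'}(r)=J_{m'-m}(r)$, which is the locally uniform limit of the spherical function as $\ell\to\infty$. The classical identities used in this section can be found in [20, Chapters 4 and 5].

The functions $e_m=d_{m0}(r)e^{im\phi}$ form an orthonormal basis of the complexified Cameron–Martin space $\mathcal H$. They satisfy $\overline{e_m}=(-1)^me_{-m}$, and
$$f=\sum_m\xi_me_m .$$
Here $\xi_0=f(o)$ is a real standard Gaussian and $\xi_1,\xi_2,\dots$ are complex standard Gaussians, all independent, and $\xi_{-m}=(-1)^m\overline{\xi_m}$. The rotation (or translation) moving $o$ a distance $r$ along $\{\phi=0\}$ acts unitarily on $\mathcal H$, with matrix $(d_{mm'}(r))$.

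For an integer $M\ge1$, let $\mathcal F_M=\sigma(\xi_m:|m|\le M)$ and $\mathbb E_M=\mathbb E[\,\cdot\mid\mathcal F_M]$. Write $f=f_{\le M}+f_{>M}$ for the corresponding splitting of the series.

We have
$$|e_m|\le\frac{(r/2)^{|m|}}{|m|!}.\tag{1}$$
For Bessel functions this is classical. On the sphere, for $m\ge0$, it follows from $|P_\ell^{(m)}|\le P_\ell^{(m)}(1)=\frac{(\ell+m)!}{2^mm!(\ell-m)!}$ on $[-1,1]$, together with $\frac{(\ell+m)!}{(\ell-m)!}\le\kappa^{2m}$.

By (1), $|e_m|\le4^{-|m|}$ on $B(o,11R)$ when $|m|\ge64R$. Interior estimates for the Helmholtz equation then give
$$\mathbb E\|f_{>M}\|_{C^1(B(o,10R))}\le C4^{-M}\qquad(1\le R\le\kappa/100,\ \ M\ge64R).\tag{2}$$

**Lemma 5.** There is $\alpha=\alpha(\kappa)\in\mathbb C$ with $|\alpha|\le C$ such that, whenever $|m|,|m'|\le M$ and $D\ge10M$,
$$|d_{mm'}(r)|\le CD^{-1/2},\qquad d_{mm'}(r)=D^{-1/2}\Big(\operatorname{Re}\big(\alpha\, i^{m-m'}e^{ir}\big)+O(M^2/D)\Big).$$
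The constants are absolute.

*Proof.* It suffices to treat the sphere. The plane then follows by letting $\ell\to\infty$ along a subsequence on which $\alpha$ converges. We may assume $M\le\kappa/10$.

Put $y=y_{mm'}=\sqrt D\,d_{mm'}$. The differential equation and normalisation of the Wigner functions become
$$y''+(1-V)y=0,\qquad V=\frac{m^2+m'^2-2mm'\cos\theta-\frac14}{D^2},\qquad\int_0^{\pi\kappa}y^2\,dr=\kappa .$$
The interval $\mathcal J=\{D\ge5M\}$ has length at least $2\kappa$. On it we have $|V|\le\frac15$ and $|V'|\le CM^2/D^3$, so $\int_{\mathcal J}|V'|\le C$.

The energy $\mathcal E=y'^2+(1-V)y^2$ satisfies $|\mathcal E'|\le2|V'|\mathcal E$. It therefore varies by a bounded factor on $\mathcal J$. Some unit interval in $\mathcal J$ has $\int y^2\le1$, and there $|y''|\le2|y|$ gives $\mathcal E\le C$. Hence $|y|+|y'|\le C$ on $\mathcal J$, which proves the first bound.

Put $z=(y-iy')e^{-ir}$. Then $y=\operatorname{Re}(ze^{ir})$ and $z'=-iVye^{-ir}$. With $r_0=\pi\kappa/2$, integration gives
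$$z(r)=z(r_0)+O(M^2/D(r))\quad\text{on }\mathcal J.$$
The ladder relation for Wigner functions reads
$$\sqrt{1-(m+\tfrac12)^2/\kappa^2}\;\,y_{m+1,m'}=y'_{mm'}+\frac{m'-(m+\frac12)\cos\theta}{D}\,y_{mm'} .$$
Evaluate it and its derivative at $r_0$. Up to errors $O(M/\kappa)$, this gives $y_{m+1,m'}=y'_{mm'}$ and $y'_{m+1,m'}=-y_{mm'}$ there. Thus
$$z_{m+1,m'}(r_0)=i\,z_{mm'}(r_0)+O(M/\kappa).$$
Iterating, and using $d_{0m'}=(-1)^{m'}d_{m'0}$, we get $z_{mm'}(r_0)=i^{m-m'}z_{00}(r_0)+O(M^2/\kappa)$. Take $\alpha=z_{00}(r_0)$ and note that $D\le\kappa$. ∎

In particular, the covariance function $d_{00}$ of $f$ satisfies $|d_{00}|\le C(1+D)^{-1/2}$.

## 3. A general reduction principle

Call a real functional $X=X(f)\in L^2$ *invariant* if it is unchanged by rotations of $f$ about $o$. For such $X$, put $X_x=X(f\circ g)$, where $g$ is any orientation-preserving isometry with $g(o)=x$. Define
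$$I(X)=\int_\Omega X_x\,dx .$$
For example, $I(H_q(\xi_0))=h_q$. The operator $I$ commutes with the projections onto Wiener chaoses, and $\mathbb E_M$ preserves invariance.

For $\mathcal F_M$-measurable $Z$, define
$$a(Z)=\tfrac12\,\mathbb E\Big[Z\sum_{|m|\le M}(|\xi_m|^2-1)\Big].$$
This does not change if $M$ is increased, and $|a(Z)|\le C\sqrt M\,\|Z\|_2$.

**Proposition 6.** Let $Z$ be invariant, centred and $\mathcal F_M$-measurable, with $\|Z\|_2\le1$.

1. $\|I(Z)-a(Z)h_2\|_2^2\le CML^3$.
2. If $M^2\le L$, then $\|I(Z)-a(Z)h_2\|_2^2\le CM^3L^2\log(2L/M^2)$.
3. If $M^2\le L$, there is a real $b$ with $|b|\le CM^{3/2}$ such that
$$\|I(Z)-a(Z)h_2-bh_4\|_2^2\le CM^3L^2\log(2M).$$

*Proof.* Let $Z=\sum_{q\ge1}Z_q$ be the chaos decomposition [21]. The variables $I(Z_q)$ are orthogonal, so we treat them separately.

Let $\mathcal H_M=\operatorname{span}\{e_m:|m|\le M\}$. Represent $Z_q$ by a symmetric tensor $T\in\mathcal H_M^{\otimes q}$, normalised so that $\|T\|=\|Z_q\|_2$. Invariance means that
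$$T_{m_1\dots m_q}=0\quad\text{unless}\quad m_1+\dots+m_q=0.\tag{3}$$
Write $|T|_1$ for the sum of the moduli of the coordinates of $T$. By (3) and Cauchy–Schwarz,
$$|T|_1^2\le(2M+1)^{q-1}.\tag{4}$$

Let $A=(d_{mm'}(r))_{|m|,|m'|\le M}$. The covariance of $(Z_q)_x$ and $(Z_q)_y$ at distance $r$ is $c_T(r)=\langle T,A^{\otimes q}T\rangle$. Hence
$$\|I(Z_q)\|_2^2=2\pi|\Omega|\int_0^{\operatorname{diam}\Omega}c_T(r)\,D(r)\,w(r)\,dr.\tag{5}$$
On the sphere, $w=1$. In the plane, $w(r)$ is the average of $|\Omega\cap(\Omega+x)|/|\Omega|$ over $|x|=r$. It lies in $[0,1]$ and is nonincreasing, by convexity.

**Step 1: the first chaos.** By (3), $Z_1=t\xi_0$ with $|t|\le1$. On the sphere, $\int_\Omega f=0$. In the plane, $\int_\Omega f=-\int_{\partial\Omega}\partial_nf$. In both cases $\|I(Z_1)\|_2\le CL$.

**Step 2: a bound for all $q\ge2$.** Write $T=\sum_me_m\otimes T_m$. By (3), the tensors $T_m$ are mutually orthogonal. So for any matrix $B$,
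$$\|(B\otimes\mathrm{Id})T\|^2=\sum_m\|Be_m\|^2\|T_m\|^2\le\max_m\|Be_m\|^2\,\|T\|^2 .$$
By symmetry the same holds when $B$ acts on the second factor.

In $\langle T,A^{\otimes q}T\rangle$, move the first factor $A$ to the left side, and bound the last $q-2$ factors by their operator norms. This gives
$$|c_T|\le\max_m\|A^*e_m\|\,\max_m\|Ae_m\|\;\|A\|^{q-2}\|T\|^2 .$$
Also $\|A\|\le1$, since $A$ is a compression of a unitary operator. By Lemma 5,
$$|c_T|\le C\,\frac MD\,\|A\|^{q-2}\|T\|^2,\qquad\|A\|\le\min\big(1,\,CM/\sqrt D\big).\tag{6}$$
For $D<10M$ these bounds follow from $\|A\|\le1$ alone. The constants do not depend on $q$.

Inserting (6) in (5), summing over $q$ and using Step 1, we get $\|I(Z)\|_2^2\le CML^3$. Since $a(Z)^2\|h_2\|_2^2\le CML^3$, part 1 follows.

From now on assume $M^2\le L$.

**Step 3: the second chaos.** By (3), $Z_2=\sum_{|m|\le M}t_m(|\xi_m|^2-1)$, with $t_m=t_{-m}$ real. We have $2\sum t_m^2\le1$ and $a(Z)=\sum t_m$. Thus $W=Z_2-a(Z)H_2(\xi_0)$ is a quadratic form of trace zero.

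On the sphere, $I(W)$ is a rotation-invariant quadratic form of trace zero. It vanishes by Schur's lemma.

In the plane, identify $\mathcal H$ with $L^2(S^1)$ by the Fourier transform. Then $e_m$ corresponds to $(i\zeta)^m$, and translation by $x$ is multiplication by $e^{-ix\cdot\zeta}$. The kernel of $W$ is $\sum t_m((\zeta\overline{\zeta'})^m-1)$, which is bounded by $CM^{3/2}|\zeta-\zeta'|$. Applying $I$ multiplies this kernel by $\int_\Omega e^{-ix\cdot(\zeta-\zeta')}dx$. By the divergence theorem, that integral is bounded by $CL/|\zeta-\zeta'|$.

In both models, therefore,
$$\|I(Z_2)-a(Z)h_2\|_2^2\le CM^3L^2 .$$

**Step 4: the chaoses $q\ge3$.** Split the integral in (5) into the *near zone* $D<10M^2$ and the *far zone* $D\ge10M^2$.

The near zone has length at most $CM^2$. By (6), it contributes at most $CM^3\|T\|^2$ to the integral.

For $q\ge5$, (6) gives $|c_T|D\le CM^4D^{-3/2}\|T\|^2$. So the far zone also contributes at most $CM^3\|T\|^2$. Summing over $q$,
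$$\sum_{q\ge5}\|I(Z_q)\|_2^2\le CM^3L^2 .$$

It remains to treat the far zone for $q=3,4$. Put $v_\pm=\sum_{|m|\le M}i^{\pm m}e_m$. For $\epsilon\in\{\pm1\}^q$, put $v_\epsilon=v_{\epsilon_1}\otimes\dots\otimes v_{\epsilon_q}$. Lemma 5 says that
$$\sqrt D\,A=\tfrac12\big(\alpha e^{ir}v_+v_+^*+\bar\alpha e^{-ir}v_-v_-^*\big),$$
up to an error $O(M^2/D)$ in each entry. So for any tensor $S\in\mathcal H_M^{\otimes q}$ with $|S|_1^2\le CM^{q-1}$, we have in the far zone
$$c_S(r)=D^{-q/2}\Big(\sum_\epsilon\alpha_\epsilon\,e^{i(\epsilon_1+\dots+\epsilon_q)r}\,|\langle v_\epsilon,S\rangle|^2+O(M^{q+1}/D)\Big).\tag{7}$$
Here the $\alpha_\epsilon$ are bounded and independent of $r$, and $|\langle v_\epsilon,S\rangle|\le|S|_1$. Three kinds of terms appear when (7) is integrated against $Dw$.

* The error term contributes at most $CM^{q+1}\int_{D\ge10M^2}D^{-q/2}dr\le CM^3$.
* The terms with $\sum\epsilon_j\ne0$ oscillate. The far zone is an interval on which $D^{1-q/2}w$ is bounded by $1$ and has at most two monotone pieces. After integration by parts, each of these terms contributes at most $C|S|_1^2\le CM^3$.
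* The terms with $\sum\epsilon_j=0$ occur only for $q=4$. They contribute at most $CM^3\int_{D\ge10M^2}D^{-1}dr\le CM^3\log(2L/M^2)$.

By (4) we may take $S=T$. This proves part 2.

**Step 5: removing the logarithm.** Let $T$ represent $Z_4$, and put
$$\beta=\langle v_+\otimes v_+\otimes v_-\otimes v_-,\,T\rangle .$$
Then $|\beta|\le CM^{3/2}$. Complex conjugation of functions fixes $T$ and exchanges $v_+$ and $v_-$. Since $T$ is symmetric, $\beta$ is real.

Set $b=\beta/\sqrt{24}$. Then $Z_4-bH_4(\xi_0)$ is represented by $S=T-\beta e_0^{\otimes4}$. By symmetry, $\langle v_\epsilon,S\rangle=0$ whenever $\sum\epsilon_j=0$. So for $S$ the far zone contributes only $O(M^3)$.

In the near zone, write
$$c_S=c_T+\beta^2d_{00}^4-2b\,\mathbb E\big[Z_4H_4(f(x))\big],\qquad d(o,x)=r .$$
The first term contributes $O(M^3)$, as before. The second contributes $O(M^3\log2M)$.

For $10M\le D<10M^2$, Lemma 5 bounds the third term by $C|\beta|\,|T|_1D^{-2}$. This range also contributes $O(M^3\log2M)$.

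Finally, let $U=\{x:D(d(o,x))<10M\}$. This set lies in one ball, or two antipodal balls, of radius $CM$. By Cauchy–Schwarz, the contribution of the third term over $U$ is at most
$$C|b|\,\Big\|\int_Uw\,H_4(f)\Big\|_2\le CM^{3/2}\Big(\int_U\int_Ud_{00}(d(x,y))^4\,dx\,dy\Big)^{1/2}\le CM^{5/2}\sqrt{\log2M}.$$
This proves part 3. ∎

**Theorem 7.** Let $s>\frac12$. Let $X$ be invariant, with $\|X\|_2\le1$ and $\|X-\mathbb E_MX\|_2\le M^{-s}$ for all $M\ge1$. Then $a(X)=\lim a(\mathbb E_MX)$ exists along dyadic $M$, and
$$|a(X)|\le C_s,\qquad|a(X)-a(\mathbb E_MX)|\le C_sM^{1/2-s}.\tag{8}$$

1. If $s<\frac32$, then $\|I(X)-\mathbb EI(X)-a(X)h_2\|_2\le C_sL^{7/4-s/2}$.
2. If $s>\frac32$, then $\|I(X)-\mathbb EI(X)-a(X)h_2-bh_4\|_2\le C_sL$ for some real $b$ with $|b|\le C_s$.

*Proof.* Put $Z^{(1)}=\mathbb E_1X-\mathbb EX$, and $Z^{(M)}=\mathbb E_MX-\mathbb E_{M/2}X$ for dyadic $M\ge2$. Then $X-\mathbb EX=\sum_MZ^{(M)}$ and $\|Z^{(M)}\|_2\le C_sM^{-s}$. This gives (8).

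By Proposition 6(1), the terms with $M^2>L$ contribute at most
$$C\sum_{M^2>L}M^{1/2-s}L^{3/2}\le CL^{7/4-s/2}$$
to either norm. If $s<\frac32$, Proposition 6(2) bounds the remaining terms by
$$CL\sum_{M^2\le L}M^{3/2-s}\sqrt{\log(2L/M^2)}\le CL^{7/4-s/2}.$$
If $s>\frac32$, use Proposition 6(3) instead. Both the coefficients of $h_4$ and the errors divided by $L$ are then summable, because $\sum_M M^{3/2-s}\sqrt{\log2M}<\infty$. ∎

## 4. Localising the component count

Fix $u$. The constants in this section do not depend on $u$, except through $(\mathrm H_\gamma)$ when $\gamma<1$. Put
$$\tau_r=\min_{B(o,r)}\max(|f-u|,|\nabla f|).$$

**Lemma 8.** For $r\ge1$ and $0<t<1$, we have $\mathbb P(\tau_r<t)\le Cr^2t^{1/2}$. In particular, $u$ is almost surely a regular value of $f$.

*Proof.* By covering, it suffices to take $r=1$. The norm $\|f\|_{C^2(B(o,2))}$ has uniformly bounded moments. It therefore exceeds $t^{-1/6}$ with probability at most $Ct^{1/2}$.

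Suppose it does not, and $\tau_1<t$. Then $|f-u|+|\nabla f|\le Ct^{5/6}$ on a ball of radius $t$ in $B(o,2)$. The vector $(f(x),\nabla f(x))$ has a bounded density on $\mathbb R^3$. So the subset of $B(o,2)$ where this inequality holds has expected area at most $Ct^{5/2}$. Markov's inequality finishes the proof. ∎

**Lemma 9.** Let $K$ be the number of components of $\{f=u\}$ meeting $B(o,1)$. Then $\|K\|_k\le C_k$ for every $k<\infty$.

*Proof.* Let $g_n$ be the Taylor polynomial of $f$ of degree $n\ge1$ in normal coordinates at $o$. Along a geodesic, $f$ is a stationary process of unit variance with spectrum in $[-1,1]$. So the homogeneous Taylor term of degree $j$ has standard deviation at most $|x|^j/j!$ at $x$.

On the circle $|x|=3$ this term is a trigonometric polynomial of degree $j$. Its maximum is thus at most $\sqrt{2j+1}$ times its quadratic mean. It follows that
$$\mathbb E\sup_{B(o,3)}|f-g_n|\le\sum_{j>n}\sqrt{2j+1}\,\frac{3^j}{j!}\le C4^{-n}.$$
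With Lemma 8, this shows that outside an event of probability $Ce^{-cn}$ we have $\tau_3\ge2^{-n}$ and $|f-g_n|<3^{-n}$ on $B(o,3)$. Assume both.

The flow of $\nabla f/|\nabla f|^2$ changes $f$ at unit rate. In $B(o,3)$ it has speed at most $2^n$ wherever $|f-u|<2^{-n}$. Flowing until $f=u$ therefore defines a continuous map
$$\{g_n=u\}\cap B(o,2)\longrightarrow\{f=u\},$$
which moves points by at most $(2/3)^n$.

The image of this map contains $\{f=u\}\cap B(o,1)$. Indeed, along the flow line through such a point, $g_n-u$ changes sign between the times $\pm3^{-n}$.

So $K$ is at most the number of components of $\{g_n=u\}\cap B(o,2)$. By Milnor's bound [22], this is at most a fixed polynomial in $n$. Since the exceptional probability is exponentially small in $n$, all moments of $K$ are bounded. ∎

Cover $B(o,r)$ by $Cr^2$ unit balls. A loop in $B(o,r)$ of diameter at least $cr$ meets at least $cr/2$ of them. By Lemma 9 and Minkowski's inequality,
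$$\big\|\#\{\text{loops in }B(o,r)\}\big\|_4\le Cr^2\quad(r\ge1),\qquad\|Y_R\|_4\le CR.\tag{9}$$
In particular, $(\mathrm H_1)$ holds. The same argument shows that on the sphere, the number of loops of diameter at least $\kappa/200$ has $L^2$ norm at most $CL$.

### The functional $X$

A loop $\Gamma$ of diameter at most $\kappa$ has a well-defined *inside*, namely its complementary component of smaller area. For $N_{LS}$, put $\omega(\Gamma)=1$. For $N_{ES}$, put $\omega(\Gamma)=1$ if $f>u$ just inside $\Gamma$, and $\omega(\Gamma)=0$ otherwise.

Let $\chi$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$, and be linear in between. Put $\chi_1=\chi$. For dyadic $R\ge2$, put $\chi_R(t)=\chi(t/R)-\chi(2t/R)$, which is supported in $[R/2,2R]$. These functions form a partition of unity on $[0,\infty)$.

Define the probability density
$$\rho_{R,\Gamma}(x)=\frac{\chi(d(x,\Gamma)/R)}{\int\chi(d(y,\Gamma)/R)\,dy},$$
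and set
$$X^R=\sum_\Gamma\omega(\Gamma)\,\chi_R(\operatorname{diam}\Gamma)\,\rho_{R,\Gamma}(o),\qquad X=\sum_{\text{dyadic }R\le\kappa/100}X^R .$$
These functionals are invariant. Only loops counted by $Y_R$ contribute to $X^R$, so
$$0\le X^R\le CR^{-2}Y_R,\qquad\|X^R\|_4\le C/R.\tag{10}$$

**Lemma 10.** We have $\|N-I(X)\|_2\le CL\log L$. If $(\mathrm H_\gamma)$ holds for some $\gamma<1$, then $\|N-I(X)\|_2\le CL$.

*Proof.* By construction,
$$I(X^R)=\sum_\Gamma\omega(\Gamma)\,\chi_R(\operatorname{diam}\Gamma)\int_\Omega\rho_{R,\Gamma}.$$

*Sphere.* Call a loop *small* if its diameter is less than $\kappa/200$, and *large* otherwise. Then $I(X)$ counts each small loop with weight $\omega$, and each large loop with a weight in $[0,1]$.

For $N_{ES}$, the small loops with $\omega=1$ are the outer boundaries of distinct components of $\{f\ge u\}$. Any other component either has a large boundary loop or lies outside all its boundary loops. At most one component with only small boundary loops is of the second kind. Indeed, if there were two, each would lie in a hole of the other, and these two small holes would cover the sphere.

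For both counts, then, $|N-I(X)|\le1+2\,\#\{\text{large loops}\}$. This has $L^2$ norm at most $CL$.

*Plane.* Bounded components of $\{f\ge u\}$ correspond to their outer boundaries, and $\Omega$ is convex. So for both counts $N=\sum_RN^R$, where
$$N^R=\sum_{\Gamma\subset\Omega}\omega(\Gamma)\chi_R(\operatorname{diam}\Gamma).$$
A loop at distance more than $2R$ from $\partial\Omega$ contributes equally to $N^R$ and $I(X^R)$.

For $R\le2\operatorname{diam}\Omega$, cover the $2R$-neighbourhood of $\partial\Omega$ by $CL/R$ balls of radius $R$. This gives
$$\|N^R-I(X^R)\|_2\le C(L/R)\|Y_R\|_2 .$$
For larger $R$, we have $N^R=0$ and $\|I(X^R)\|_2\le CL^2/R$. Summing over dyadic $R$ proves both claims. ∎

**Lemma 11.** If $(\mathrm H_\gamma)$ holds with $0\le\gamma\le1$, then $\|X\|_2\le C$ and $\|X-\mathbb E_MX\|_2\le CM^{\gamma-2}$ for all $M\ge1$.

*Proof.* The first claim follows from (10). For the second, we start with a deterministic stability estimate.

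Let $\tilde f$ be smooth, with $\|\tilde f-f\|_{C^1(B(o,10R))}\le\eta\le\tau/4$, where $\tau=\tau_{10R}$. Put $f_t=f+t(\tilde f-f)$ for $0\le t\le1$. On $\{f_t=u\}\cap B(o,10R)$ we have $|\nabla f_t|\ge\tau/2$. So the level curves move by an isotopy, with normal speed at most $2\eta/\tau\le\frac12$.

This isotopy maps the loops of $f$ in $B(o,6R)$ injectively to loops of $\tilde f$, and it preserves $\omega$. Every loop of $\tilde f$ in $B(o,4R)$ is obtained in this way. On the loops involved, $\chi_R(\operatorname{diam}\Gamma)\rho_{R,\Gamma}(o)$ is $C$-Lipschitz for the Hausdorff distance. Hence
$$|X^R(f)-X^R(\tilde f)|\le C\,\frac\eta\tau\;\#\{\text{loops of }f\text{ in }B(o,6R)\}.\tag{11}$$

Now let $M\ge64R$, and obtain $\tilde f$ from $f$ by resampling the modes $|m|>M$ independently. By (2) and Lemma 8, outside an event of probability $Ce^{-cM}$ we have $\tau\ge2^{-M}$ and may take $\eta=3^{-M}$.

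Off the exceptional event, use (11) and (9). On it, use Hölder's inequality and (10). This gives
$$\|X^R-\mathbb E_MX^R\|_2\le\|X^R(f)-X^R(\tilde f)\|_2\le Ce^{-cM}.$$
Therefore
$$\|X-\mathbb E_MX\|_2\le\sum_{R\le M/64}Ce^{-cM}+\sum_{R>M/64}CR^{\gamma-2}\le CM^{\gamma-2}.\qquad∎$$

## 5. Proof of Theorem 1 and Corollary 2

Write $X=X(f,u)$ and put $a_L(u)=a(X)$. Since $(\mathrm H_1)$ holds, Lemma 11 lets us apply Theorem 7(1), with $s=1$, to a constant multiple of $X$. Together with Lemma 10, this gives
$$\|N-\mathbb EN-a_L(u)h_2\|_2\le CL^{5/4}.$$

It remains to identify $a_L$. Use a superscript $(\ell)$ for the sphere and $(\infty)$ for the plane. The functional $X^{(\infty)}$ does not depend on $L$. Write $a_\infty(u)=a(X^{(\infty)})$. By Lemma 10, $\mathbb EX^{(\infty)}=\nu(u)$.

**Convergence.** Build all the fields from the same variables $\xi_m$, in normal coordinates at $o$. By (1) and elliptic estimates, $f^{(\ell)}\to f^{(\infty)}$ in $C^1_{\rm loc}$ almost surely. The metrics converge as well.

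The isotopy argument behind (11) shows that each $X^R$ converges almost surely. By (10), $X^{(\ell)}\to X^{(\infty)}$ in $L^2$. The same argument, applied to $f$ plus a small constant, shows that $u\mapsto X^{(\infty)}(f,u)$ is continuous in $L^2$.

For fixed $M$, the map $X\mapsto a(\mathbb E_MX)$ is continuous on $L^2$. The bounds (8) are uniform in $\ell$ and $u$. Hence $a_L\to a_\infty$ pointwise and boundedly, and $a_\infty$ is continuous.

**Scaling.** For $t>0$ we have $X(tf,u)=X(f,u/t)$. On the sphere, $f$ is a standard Gaussian vector in a space of dimension $2\ell+1$. Differentiating the density of $tf$ gives
$$\frac{d}{dt}\Big|_{t=1}\mathbb EX^{(\ell)}(f,u/t)=\mathbb E\Big[X^{(\ell)}(f,u)\sum_{|m|\le\ell}(|\xi_m|^2-1)\Big]=2a_L(u).$$
At $u=0$ the left side vanishes. So $a_L(0)=0$, and hence $a_\infty(0)=0$.

For $u\ne0$, the identity says that $\frac d{du}\mathbb EX^{(\ell)}=-2a_L(u)/u$. Integrate this and let $\ell\to\infty$. For $u_1,u_2$ of the same sign we obtain
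$$\nu(u_2)-\nu(u_1)=-2\int_{u_1}^{u_2}a_\infty(u)\,\frac{du}u .$$
Thus $\nu$ is $C^1$ away from $0$, and $a_\infty(u)=-\frac12u\nu'(u)$. This proves Theorem 1. ∎

Parts 1 and 2 of Corollary 2 follow at once. Part 3 follows from the known asymptotic normality of $h_2$, whose proof we recall.

On the sphere, $h_2$ is a multiple of a centred chi-square variable with $2\ell+1$ degrees of freedom.

In the plane, $h_2=\sum_j\mu_j(G_j^2-1)$, where the $G_j$ are independent standard Gaussians and the $\mu_j$ are the eigenvalues of the form $h\mapsto\int_\Omega|h|^2$ on $\mathcal H$. Enclose $\Omega$ in a disc of radius $CL$ about $o$. Landau's bound $|J_m(r)|\le r^{-1/3}$ [23] gives
$$\max_j\mu_j\le\sup_m2\pi\int_0^{CL}J_m(r)^2\,r\,dr\le CL^{4/3}=o(\|h_2\|_2).$$
So Lindeberg's theorem applies. ∎

## 6. Nonzero levels

We use two published results.

**(A) Muirhead, Rivera and Vanneuville [17].** For the random plane wave and $v>0$, the probability that $\{f\le v\}$ crosses a rectangle of fixed aspect ratio lengthwise tends to $1$ as the rectangle grows. Joining finitely many such crossings into a circuit shows that, in the plane, $p(R,v)\to0$ as $R\to\infty$ for every $v>0$.

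**(B) Muirhead [18, Theorem 1.1 and its continuous version].** Let $E_1,E_2$ be increasing events for a continuous Gaussian field, supported on compact domains $U_1,U_2$. Then for $\varepsilon>0$,
$$\mathbb P(f\in E_1\cap E_2)\le\mathbb P(f+\varepsilon\in E_1)\,\mathbb P(f+\varepsilon\in E_2)+\frac C{\varepsilon^2}\sup_{x\in U_1,\,y\in U_2}|\operatorname{Cov}(f(x),f(y))| .$$

### Proof of Theorem 4

Let $E(x,R,v)$ be the event that $\{f\ge v\}$ connects $B(x,R)$ to $\partial B(x,2R)$.

Suppose $\lambda\ge20$ and $\lambda R\le\kappa/4$. Cover each of the circles $\partial B(o,\lambda R)$ and $\partial B(o,2\lambda R)$ by $C\lambda$ balls of radius $R$ centred on it. A path joining the circles meets a ball from each family and leaves its double. So
$$p(\lambda R,v)\le C\lambda^2\sup_{\lambda R\le d(x,y)\le3\lambda R}\mathbb P\big(E(x,R,v)\cap E(y,R,v)\big).\tag{12}$$
Let $(\mathrm P_t)$ be the statement of the theorem for the exponent $t$ and all $v>0$.

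**Step 1: $(\mathrm P_{1/5})$ holds.** This step is the standard renormalisation used in [18, 19]. Fix $v>0$ and put
$$R_n=20^nR_0,\qquad v_0=v/2,\qquad v_{n+1}=v_n+R_n^{-1/8},\qquad p_n=p(R_n,v_n).$$
Combine (12) with (B) and the bound $|d_{00}|\le CD^{-1/2}$. As long as $R_{n+1}\le\kappa/4$, this gives
$$p_{n+1}\le C_*\big(p_n^2+R_n^{-1/4}\big).$$

Put $\delta=1/(4C_*)$. Choose $R_0$ so large that $R_0^{-1/4}\le\delta^2$, that $v_n\le v$ for all $n$, and that $p(R_0,v/3)<\delta$ in the plane. The last condition can be met by (A). By the local convergence in Section 5, $p_0\le\delta$ also holds on the sphere for large $\ell$.

Since $20^{-1/4}<\frac12$, induction gives $p_n\le\delta2^{-n}\le CR_n^{-1/5}$. Intermediate radii are handled by (12) with $20\le\lambda\le400$. The finitely many remaining $\ell$ only affect the constant.

**Step 2: $(\mathrm P_t)$ implies $(\mathrm P_{3t/2})$ for $t\ge\frac15$.** Fix $v>0$. Let $R$ be large, and put $\lambda=R^{1/25}$ and $M=\lceil64R\rceil$. Take $x,y$ as in (12), and expand $f$ in modes about $x$.

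Let $\tilde f$ be obtained by resampling the *low* modes $|m|\le M$. Then $\tilde f$ has the law of $f$ and is independent of $f_{\le M}$. We show that $f$ is close to $f_{\le M}$ near $x$, and close to $\tilde f$ near $y$.

By (2), $|f-f_{\le M}|\le v/2$ on $B(x,2R)$, outside an event of probability $Ce^{-cR}$.

On $B(y,2R+1)$, the distance $r$ from $x$ satisfies $D(r)\ge\lambda R/4\ge10M$. By Lemma 5, at each point of this ball,
$$\mathbb E|f-\tilde f|^2=2\sum_{|m|\le M}d_{m0}(r)^2\le C/\lambda .$$
The function $h=f-\tilde f$ solves the Helmholtz equation, so $|h(z)|^k\le C_k\int_{B(z,1)}|h|^k$. Gaussian moment bounds now give, for every $k\ge2$,
$$\mathbb P\Big(\sup_{B(y,2R)}|f-\tilde f|>v\Big)\le C_{k,v}\,R^2\lambda^{-k/2}.$$
For large $k$, this is $O(R^{-2t})$.

Suppose neither exceptional event occurs and $E(x,R,2v)\cap E(y,R,2v)$ holds. Then $f_{\le M}$ satisfies $E(x,R,3v/2)$, and $\tilde f$ satisfies $E(y,R,v)$. These two events are independent. The first has probability at most $p(R,v)+Ce^{-cR}$, and the second has probability $p(R,v)$.

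By (12) and $(\mathrm P_t)$,
$$p(R^{26/25},2v)\le CR^{2/25-2t}.$$
For $t\ge\frac15$ we have $\frac{25}{26}\big(2t-\frac2{25}\big)\ge\frac32t$. Since $v>0$ was arbitrary, $(\mathrm P_{3t/2})$ follows. Iterating Step 2 proves the theorem. ∎

### Proof of Theorem 3

Suppose first that $(\mathrm H_\gamma)$ holds at the level $u$ for some $\gamma<\frac12$. We may assume $\gamma\ge0$. By Lemma 11, Theorem 7(2) applies to a constant multiple of $X$, with $s=2-\gamma>\frac32$. Lemma 10 replaces $I(X)$ by $N$ at a cost of $O(L)$. This gives the stated expansion.

It remains to verify $(\mathrm H_0)$ for $u\ne0$. By the symmetry $f\mapsto-f$, we may assume $u>0$.

For $R\ge16$, cover $B(o,4R)$ by a bounded number of balls of radius $R/10$. A loop counted by $Y_R$ meets one of these balls and leaves its double. Hence $\mathbb P(Y_R>0)\le Cp(R/10,u)$.

By Hölder's inequality, (9), and Theorem 4 with $t=4$,
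$$\|Y_R\|_2\le\|Y_R\|_4\,\mathbb P(Y_R>0)^{1/4}\le C_u .$$
For $R<16$, the bound follows from (9). ∎
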